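# Rotation axes and non-linear finite groups of diffeomorphisms of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 14$, we construct a finite group which acts smoothly and faithfully on the sphere $S^n$ but is not isomorphic to a subgroup of $\mathrm O(n+1)$. This settles a question left open by Zimmermann, who obtained such groups for continuous actions. The analogous statement holds for discs and Euclidean spaces of dimension at least $15$. Moreover, the degree needed to represent all finite subgroups of $\mathrm{Diff}(S^n)$ faithfully grows faster than any polynomial in $n$. The actions are built from a torsion subcomplex for $\mathrm{PSL}_2(\mathbb F_p)$.

**Axes de rotation et groupes finis non linéaires de difféomorphismes des sphères**

**Résumé.** Pour tout $n\ge14$, nous construisons un groupe fini qui agit fidèlement par difféomorphismes sur $S^n$ sans être isomorphe à un sous-groupe de $\mathrm O(n+1)$. Ceci résout une question laissée ouverte par Zimmermann. Le degré nécessaire pour représenter fidèlement tous les sous-groupes finis de $\mathrm{Diff}(S^n)$ croît plus vite que tout polynôme en $n$.

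## 1. Version française abrégée

Un groupe fini de difféomorphismes de $S^n$ est-il toujours isomorphe à un sous-groupe de $\mathrm O(n+1)$ ? C'est le cas pour $n\le3$, ainsi que pour les $p$-groupes. Zimmermann [Zi] a trouvé des contre-exemples parmi les groupes d'homéomorphismes, et a laissé ouvert le cas différentiable.

### Groupes finis de difféomorphismes

**Théorème 1.1** (cf. theorem 2.1). *Pour tout $n\ge15$, il existe un groupe fini qui agit fidèlement par difféomorphismes sur le disque $D^n$, sur $\mathbb R^n$ et sur $S^{n-1}$, et qui ne se plonge pas dans $\mathrm{GL}_n(\mathbb R)$.*

Notre plus petit exemple est le produit central $\mathrm{SL}_2(\mathbb F_{11})\circ Q_8$. Il agit sur $S^{14}$, alors que ses représentations réelles fidèles sont de degré au moins $20$.

### Axes de rotation

Rahm [Ra] lit la torsion homologique des groupes de Bianchi sur un graphe d'axes de rotation. Nous partons d'un graphe analogue pour $\mathrm{PSL}_2(\mathbb F_p)$, dû à Oliver et Segev [OS], et nous le complétons en un disque par des anses permutées librement. Les stabilisateurs des sommets agissent par rotations, ce qui fournit l'énoncé suivant, dont découle le théorème 1.1.

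**Théorème 1.2** (cf. theorem 2.4). *Soit $p\equiv11 \pmod{24}$ un nombre premier. Il existe une action différentiable fidèle de $\mathrm{PSL}_2(\mathbb F_p)$ sur $D^p$, et un fibré en droites quaternioniennes $\mathrm{SL}_2(\mathbb F_p)$-équivariant au-dessus de $D^p$, sur lequel $-1$ agit par $-1$.*

## 2. Introduction

We compare the finite groups of diffeomorphisms of a sphere with its finite groups of isometries. A smooth action of a finite group on $S^n$ need not be conjugate to an orthogonal action. One can still ask:

*If a finite group acts smoothly and faithfully on $S^n$, is it isomorphic to a subgroup of $\mathrm O(n+1)$?*

The answer is yes for $n\le2$ by classical results, and for $n=3$ by geometrisation [DL]. It is yes for orientation-preserving actions on $S^4$, by work of Mecchia and Zimmermann completed by Chen, Kwasik and Schultz [CKS]. For groups of prime power order, it is yes in every dimension [DH]. Likewise, a finite group acting smoothly and faithfully on an acyclic manifold of dimension $n=3$ or $4$ embeds in $\mathrm O(n)$ [GMZ].

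For continuous actions, Zimmermann [Zi] gave counterexamples in every dimension $n>5$, using the double suspension theorem, and he left the smooth case open. We know of no earlier smooth counterexample, on spheres, discs or Euclidean spaces.

### Finite groups of diffeomorphisms

We answer the question in the negative. All spheres, discs and Euclidean spaces carry their standard smooth structures.

**Theorem 2.1.** *For every $n\ge15$, there is a finite group which acts smoothly and faithfully on the disc $D^n$, on its interior $\mathbb R^n$ and on its boundary $S^{n-1}$, and which is not isomorphic to a subgroup of $\mathrm{GL}_n(\mathbb R)$.*

By a theorem of Mundet i Riera [Mu], a finite subgroup of $\mathrm{Diff}(S^n)$ has an abelian subgroup whose index and rank are bounded in terms of $n$. So it has a faithful representation of degree bounded in terms of $n$. No such bound can be polynomial.

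**Theorem 2.2.** *Let $\varepsilon>0$. For all sufficiently large $n$, the group $\mathrm{Diff}(S^n)$ contains a finite subgroup which has no faithful complex representation of degree less than $n^{(1-\varepsilon)\log_2 n}$.*

The groups in question are explicit. Throughout, $p$ is a prime with $p\equiv11\pmod{24}$, and
$$\widetilde G=\mathrm{SL}_2(\mathbb F_p),\qquad G=\mathrm{PSL}_2(\mathbb F_p).$$
Given groups $A_1,\dots,A_r$, each with centre $\{\pm1\}$, their *central product* $A_1\circ\dots\circ A_r$ is the quotient of $A_1\times\dots\times A_r$ by the group of sign vectors with product $1$. We write $\widetilde G^{\circ r}$ for the central product of $r$ copies of $\widetilde G$. We write $K_k$ for the central product of the quaternion group $Q_8$ with $k-1$ dihedral groups of order $8$. It is extraspecial of order $2^{2k+1}$.

**Proposition 2.3.** *Let $k,r\ge1$.*

1. *The group $\widetilde G\circ K_k$ acts smoothly on the disc of dimension $p+2^{k+1}$. Its faithful real representations have degree at least $(p-1)2^k$.*
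2. *The group $\widetilde G^{\circ r}$ acts smoothly on the disc of dimension $rp+2^{r+1}$. Its faithful complex representations have degree at least $\left(\frac{p+1}2\right)^r$.*

*Both actions are faithful on the interior and on the boundary.*

| Group | Sphere acted on | Lower bound for a faithful real degree |
|---|---|---|
| $\mathrm{SL}_2(\mathbb F_{11})\circ Q_8$, of order $5280$ | $S^{14}$ | $20$ |
| $\mathrm{SL}_2(\mathbb F_{11})\circ K_2$ | $S^{18}$ | $40$ |
| $\mathrm{SL}_2(\mathbb F_{11})\circ K_3$ | $S^{26}$ | $80$ |
| $\mathrm{SL}_2(\mathbb F_{11})^{\circ5}$ | $S^{118}$ | $7776$ |
| $\mathrm{SL}_2(\mathbb F_{59})^{\circ5}$ | $S^{358}$ | $24\,300\,000$ |

*Figure 1. Examples for proposition 2.3.*

These examples all come from one vector bundle. Let $\widetilde G$ act on a space through $G$. We call a $\widetilde G$-equivariant vector bundle on this space *odd* if $-1\in\widetilde G$ acts on each fibre as the scalar $-1$. Over a point, a non-zero odd complex bundle has rank at least $(p+1)/2$. Over a suitable disc, rank $2$ suffices.

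**Theorem 2.4.** *There is a smooth faithful action of $G$ on a disc $D$ of dimension $p$, together with a smooth odd quaternionic line bundle $L$ over $D$.*

Our approach to theorem 2.4 has a parallel in Rahm's treatment of the Bianchi groups [Ra]. He shows that their homological torsion is governed by the *torsion subcomplex*, a graph whose cell stabilisers are finite rotation groups. He analyses this graph through the correspondence between the rotation axes at a vertex and the cyclic subgroups of its stabiliser.

Here, we define a graph from the cyclic subgroups of $G$, and check that its homological torsion is that of a point. The graph is then the torsion subcomplex of a contractible complex. The bundle has to be constructed only over the graph, where it comes from rotation groups.

Several ingredients are known:

- Actions on discs without fixed points go back to Floyd and Richardson [FR], and the general theory is Oliver's [O1].
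- Our graph, and its completion to an acyclic complex, are due to Oliver and Segev [OS, §3]. We include proofs because we need the stabilisers explicitly.
- Thickening a complex by equivariant handles is a method of Edmonds and Lee [EL]. Equivariant bundles over contractible complexes were studied by Oliver [O2].
- The character that we use is the Brauer lift, as in Quillen's work [Qu]. Representations of Oliver–Segev graphs of groups in compact Lie groups appear, for another purpose, in [SC].

Our contribution is the bundle of theorem 2.4 and its use for central products.

*Proof of proposition 2.3, assuming theorem 2.4.* We first construct the actions. Quaternionic scalars act on the right.

For (1), the group $K_k$ acts faithfully and $\mathbb H$-linearly on $U=\mathbb H\otimes_{\mathbb R}(\mathbb R^2)^{\otimes(k-1)}$, with $Q_8$ acting by left multiplication on the first factor. Let
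$$E=\mathrm{Hom}_{\mathbb H}(L,U).$$
This is a real vector bundle over $D$ of rank $2^{k+1}$. A pair $(g,\kappa)\in\widetilde G\times K_k$ acts on it by $\phi\mapsto\kappa\phi g^{-1}$. The pair acts trivially on the base exactly when $g=\pm1$. It then acts trivially on the fibres exactly when $\kappa=g$. So $\widetilde G\circ K_k$ acts faithfully on $E$.

For (2), regard $L$ as a complex bundle of rank $2$. Let $E$ be the external tensor product of $r$ copies of $L$ over $D\times\dots\times D$. It has real rank $2^{r+1}$. The elements of $\widetilde G^r$ acting trivially on the base are the sign vectors, and each acts on the fibres by the product of its signs. So $\widetilde G^{\circ r}$ acts faithfully on $E$.

In both cases, take the unit disc bundle of $E$ for an invariant metric, and round its corners equivariantly. Non-equivariantly, $E$ is a trivial bundle over a product of discs, so the result is a standard disc of the stated dimension. The action on the interior is faithful by density. The action on the boundary is faithful because the boundary contains the unit sphere bundle of $E$.

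We now bound the degrees. A faithful complex representation of $A_1\circ\dots\circ A_r$ has an irreducible constituent on which the central involution acts as $-1$. Its character is $\chi_1\otimes\dots\otimes\chi_r$, where each $\chi_i$ is irreducible and satisfies $\chi_i(-1)=-\chi_i(1)$.

Since $p\equiv3\pmod4$, the characters of $\widetilde G$ with this property have degree $p-1$, $p+1$ or $(p+1)/2$, and those of degree $(p+1)/2$ are not real-valued [FH, §5.2]. This proves (2).

The extraspecial group $K_k$ has exactly one such character $\theta$. It has degree $2^k$ and is real-valued. If the complexification of a real representation contains $\chi\otimes\theta$, then it also contains $\overline\chi\otimes\theta$. So its degree is at least $\min(p-1,\,p+1)\cdot2^k$, which proves (1). ∎

*Proof of theorems 2.1 and 2.2.* By taking the product with a disc carrying the trivial action, we can increase the dimension in proposition 2.3 at will.

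Take $p=11$. Then (1) proves theorem 2.1 for
$$11+2^{k+1}\le n<10\cdot2^k .$$
These intervals start at $n=15$. They leave no gaps, because $11+2^{k+2}\le10\cdot2^k$ for all $k\ge1$.

For theorem 2.2, let $n$ be large and put $r=\lfloor\log_2n\rfloor-2$. By the prime number theorem for arithmetic progressions, there is a prime $p\equiv11\pmod{24}$ with $n/(4r)\le p\le n/(2r)$. Then $rp+2^{r+1}\le n$, so $\widetilde G^{\circ r}$ acts faithfully on $S^n$. Its faithful representations have degree at least
$$\left(\frac n{8r}\right)^r=n^{(1-o(1))\log_2n}.\qquad ∎$$

It remains to prove theorem 2.4.

### Rotation axes

We use the following classical facts on $G$ and its action on the projective line $\mathbb P^1=\mathbb P^1(\mathbb F_p)$; see [Hu, II.8]. Normalisers in $G$ are denoted by $N(\cdot)$.

- The stabiliser of a point of $\mathbb P^1$ is upper triangular in a suitable basis, and has order $p(p-1)/2$. An element of order $p$ fixes exactly one point.
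- The *split tori* are conjugate cyclic groups of order $(p-1)/2$, which is prime to $6$. Each is the pointwise stabiliser of a pair of points. Its non-trivial elements fix no other point, and its normaliser swaps the two points.
- The *non-split tori* are conjugate cyclic groups of order $(p+1)/2$, which is divisible by $6$ and not by $4$.
- Every non-trivial element of order different from $p$ lies in a unique torus $T$. The normaliser of any non-trivial subgroup of $T$ is $N(T)$, which is dihedral of order $2|T|$.
- The Sylow $2$-subgroups are Klein four-groups. Their normalisers are isomorphic to the alternating group $\mathcal A_4$.

The tori play the role of rotation axes. The elements of $T$ are the rotations around the axis, and the other elements of $N(T)$ are half-turns reversing it. A subgroup $C$ of order $2$ or $3$ lies in a unique non-split torus $T_C$, which we call its *axis*. Every non-split torus is the axis of exactly one subgroup of order $2$.

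We define a finite graph $X$. Its vertices are the points of $\mathbb P^1$, the split tori, the non-split tori and the four-groups. Its edges are as follows.

- For each split torus $R$ and each point $x$ fixed by $R$, an edge $(R,x)$ joins $R$ to $x$.
- For each split torus or four-group $A$, and each subgroup $C\le N(A)$ of order $2$ or $3$, an edge $(A,C)$ joins $A$ to the axis $T_C$.

The group $G$ acts on $X$. No edge is inverted, because each edge joins vertices of different kinds.

**Theorem 2.5** (cf. [OS]). *For every non-trivial solvable subgroup $F\le G$, the fixed set $X^F$ is a non-empty tree.*

The proof is a case by case study, based on the following list of stabilisers.

**Lemma 2.6.** *The graph $X$ has four orbits of vertices and four orbits of edges, with these stabilisers.*

| Vertex | point $x$ | split torus $R$ | non-split torus $T$ | four-group $V$ |
|---|---|---|---|---|
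| Stabiliser | $G_x$, of order $p(p-1)/2$ | dihedral, of order $p-1$ | dihedral, of order $p+1$ | $\mathcal A_4$ |

| Edge | $(R,x)$ | $(R,C)$, with $C$ of order $2$ | $(V,C)$, with $C$ of order $2$ | $(V,C)$, with $C$ of order $3$ |
|---|---|---|---|---|
| Stabiliser | $R$ | $C$ | $V$ | $C$ |

*Proof.* The first table restates the facts above. The group $N(R)$ permutes the two fixed points of $R$ transitively, with stabiliser $R$. As $|R|$ is prime to $6$, the group $N(R)$ has no element of order $3$, and its subgroups of order $2$ are conjugate and self-normalising in it. In $N(V)\cong\mathcal A_4$, the subgroups of order $2$ are conjugate and have normaliser $V$. Those of order $3$ are conjugate and self-normalising. ∎

*Proof of theorem 2.5.* First let $F$ have prime order $\ell$. We read off the fixed cells from lemma 2.6.

*Case $\ell=p$.* The fixed set is a single point of $\mathbb P^1$.

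*Case $\ell\mid(p-1)/2$.* The fixed set consists of the split torus containing $F$, its two fixed points, and the two edges joining it to them.

*Case $\ell\mid p+1$, $\ell\ge5$.* The fixed set is the single vertex given by the non-split torus containing $F$.

*Case $\ell=3$.* The fixed vertices are $T_F$ and the four-groups $V$ normalised by $F$. The fixed edges are the edges $(V,F)$. So $X^F$ is a star with centre $T_F$.

*Case $\ell=2$.* The fixed vertices are

- the split tori $R$ normalised by $F$;
- the four-groups $V$ containing $F$;
- the axes $T_C$ of the subgroups $C$ of order $2$ which commute with $F$.

The fixed edges are the edges $(R,F)$, and the edges $(V,C)$ with $F,C\le V$. Take $T_F$ as a root. Each $R$ and each $V$ is joined to the root by exactly one edge. Each $T_C$ with $C\neq F$ lies on exactly one fixed edge, which joins it to the four-group $FC$. This accounts for all fixed edges, so $X^F$ is a tree.

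A general non-trivial solvable $F$ has a series $F_1\lhd F_2\lhd\dots\lhd F_s=F$ with $F_1$ of prime order. If $X^{F_i}$ is a non-empty tree, then $F_{i+1}$ acts on this finite tree without inversions, so its fixed set is a non-empty subtree. We conclude by induction. ∎

### Homological torsion

Theorem 2.5 removes the homological obstructions to completing $X$ by free cells. The argument is that of [O1, OS]. It uses two standard results on a finitely generated $\mathbb Z$-free $\mathbb ZG$-module $P$.

- If $P$ is projective over every Sylow subgroup, then $P$ is projective [Br, VI.8].
- If $P$ is projective, and stably free over every hyperelementary subgroup, then $P$ is stably free [Sw, §9].

Sylow subgroups and hyperelementary subgroups are solvable.

**Proposition 2.7.** *There is a finite contractible $G$-CW complex $Z$, obtained from $X$ by attaching free orbits of cells of dimensions $1$, $2$ and $3$.*

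*Proof.* Attach finitely many free orbits of $1$-cells and $2$-cells to $X$ so as to obtain a simply connected complex $Y$. Put $P=\mathrm H_2(Y;\mathbb Z)$.

Let $H\le G$ be non-trivial and solvable. The torsion subcomplex of $Y$ for the action of $H$ is
$$\Sigma=\bigcup_{1\neq F\le H}X^F .$$
Any intersection of some of the $X^F$ is the fixed set of a non-trivial subgroup of $H$, and hence a non-empty tree. By the Mayer–Vietoris sequence and induction, $\Sigma$ is acyclic.

The relative cellular chain groups $C_i=C_i(Y,\Sigma)$ are finitely generated free $\mathbb ZH$-modules, and we obtain an exact sequence
$$0\to P\to C_2\to C_1\to C_0\to0 .$$
So $P$ is stably free over $\mathbb ZH$. By the two results just quoted, $P\oplus(\mathbb ZG)^a\cong(\mathbb ZG)^b$ for some $a$ and $b$.

Attach $a$ free orbits of $2$-cells along constant maps. The second homology group becomes free of rank $b$. By the Hurewicz theorem, we can attach $b$ free orbits of $3$-cells along a basis of it. The resulting complex $Z$ is simply connected and acyclic, hence contractible. ∎

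### Quaternionic line bundles

For the construction of the bundle, too, only the torsion subcomplex matters.

**Proposition 2.8.** *The complex $Z$ carries an odd quaternionic line bundle.*

*Proof.* We identify $\mathrm{Sp}(1)$ with $\mathrm{SU}(2)$. Choose an injective homomorphism $\iota\colon\mathbb F_{p^2}^\times\to\mathbb C^\times$. For $g\in\widetilde G$ with eigenvalues $\lambda,\lambda^{-1}$, put
$$\beta(g)=\iota(\lambda)+\iota(\lambda)^{-1}.$$
This is a class function on $\widetilde G$, and $\beta(-1)=-2$.

We claim that for each vertex $v$, the restriction of $\beta$ to the stabiliser $\widetilde G_v$ is the trace of a homomorphism $\rho_v\colon\widetilde G_v\to\mathrm{SU}(2)$.

If $v\in\mathbb P^1$, then $g\in\widetilde G_v$ acts on the line $v$ by a scalar $\lambda(g)$. We set $\rho_v(g)=\mathrm{diag}\bigl(\iota(\lambda(g)),\iota(\lambda(g))^{-1}\bigr)$.

Otherwise $\widetilde G_v$ has order prime to $p$, by lemma 2.6. Its representation on $\mathbb F_p^2$ then lifts to a complex representation whose eigenvalues are the images under $\iota$ of the original ones [Se, §§15.5, 18.1]. This lift has determinant $1$, and can be made unitary. The claim follows.

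Over the orbit of $v$, take the bundle $\widetilde G\times_{\widetilde G_v}\mathbb H$ defined by $\rho_v$. It is odd, because $\beta(-1)=-2$. As $\beta$ is a class function, the fibre over every vertex of $X$ has trace $\beta$.

Choose an edge $e$ in each orbit. The fibres over its two ends give two homomorphisms $\widetilde G_e\to\mathrm{SU}(2)$ with the same trace. These are conjugate in $\mathrm U(2)$, hence in $\mathrm{SU}(2)$. So the two fibres are isomorphic quaternionic representations of $\widetilde G_e$. Such an isomorphism extends the bundle over $e$, and translation by $\widetilde G$ extends it over the orbit of $e$. We obtain an odd bundle over $X$.

Now consider a free orbit of $j$-cells, with $1\le j\le3$, and one cell in it. The pull-back of the bundle to the attaching sphere $S^{j-1}$ is trivial, because $\mathrm{Sp}(1)$ is $2$-connected. So the bundle extends over this cell. The stabiliser of the cell in $\widetilde G$ is $\{\pm1\}$, which we let act by scalars. Translation by $\widetilde G$ then extends the odd bundle over the whole orbit. By induction, it extends over $Z$. ∎

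### Smooth discs

We now replace the cells of $Z$ by handles. Let $W$ be the orthogonal representation of $G$ on the real functions on $\mathbb P^1$ with sum zero. It has dimension $p$.

**Lemma 2.9.**

1. *For $g\neq1$, the subspace $W^g$ has codimension at least $5$.*
2. *For every edge $e$ of $X$, we have $\dim W^{G_e}\ge2$.*
3. *If $v$ is an end of $e$, then some unit vector of $W$ has stabiliser exactly $G_e$ in $G_v$.*

*Proof.* For (1), we may assume that $g$ has prime order $\ell$. It fixes at most two points of $\mathbb P^1$. So the codimension is at least $(p-1)(1-1/\ell)\ge5$.

For (2), it suffices that $G_e$ have at least three orbits on $\mathbb P^1$. A split torus has four orbits. The other edge stabilisers have order at most $4$, while $|\mathbb P^1|\ge12$.

For (3), we find a non-empty proper subset of $\mathbb P^1$ whose stabiliser in $G_v$ is $G_e$. Its indicator function, minus the mean value and normalised, is then the required vector.

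If $v=x$ is a point and $e=(R,x)$, take the singleton consisting of the other fixed point of $R$.

In the remaining cases, $G_v$ has a free orbit on $\mathbb P^1$. Indeed, $N(T)$ and $N(V)$ have order prime to $p(p-1)/2$, so they act freely. The group $N(R)$ acts freely away from the two fixed points of $R$, since involutions fix no point. Take the subset $G_e\,y$, for a point $y$ in a free orbit of $G_v$. ∎

**Proposition 2.10.** *There is a smooth faithful action of $G$ on the standard disc of dimension $p$ which is $G$-homotopy equivalent to $Z$.*

*Proof.* By a *framing* of a $G$-manifold $M$, we mean an equivariant isomorphism $TM\cong M\times W$. We build framed manifolds, one orbit of handles at a time.

*The vertices.* For every vertex $v$ of $X$, take a copy $\{v\}\times B(W)$ of the unit ball of $W$. Let $G$ act on the disjoint union by $g(v,w)=(gv,gw)$. This manifold is framed.

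*The edges.* Choose an edge $e$ in each orbit. Let $v,v'$ be its ends, and let $w,w'$ be unit vectors given by lemma 2.9(3) for these ends. By lemma 2.9(2), there is a rotation $\varrho\in\mathrm{SO}(W^{G_e})$ with $\varrho w=-w'$. Extend $\varrho$ by the identity on the orthogonal complement of $W^{G_e}$. It is then joined to the identity by a path of isometries of $W$ commuting with $G_e$.

Attach a handle $[0,1]\times B_\delta(w^\perp)$, where $B_\delta$ is a small ball. At $0$, use the exponential map of the unit sphere at $(v,w)$. At $1$, use $\varrho$ followed by the exponential map at $(v',w')$. Both attaching maps are $G_e$-equivariant.

Identify the tangent spaces of the handle with $\mathbb Rw\oplus w^\perp=W$. At the two ends of the core, the given framings are the identity and $\varrho$. So the path above extends the framing $G_e$-equivariantly over the handle. We attach all $G$-translates of this handle as well.

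For small $\delta$, the attaching regions are disjoint, for three reasons. The points $(v,w)$ and $(v',w')$ have stabiliser exactly $G_e$. They lie over vertices of different kinds. Finally, the four orbits of edges have stabilisers of different orders, namely $(p-1)/2$, $2$, $4$ and $3$.

The resulting framed manifold retracts by an equivariant deformation onto a copy of $X$, formed by the cores of the handles and the radii leading to them.

*The free cells.* Let $M$ be the framed manifold constructed so far, and let $f\colon S^j\to M$, with $0\le j\le2$, represent the attaching map of the next cell of $Z$.

The manifold $M$ has handles of index at most $3$. Dually, it is obtained from a collar of $\partial M$ by attaching handles of index at least $p-3$. So the pair $(M,\partial M)$ is $(p-4)$-connected, and $f$ can be deformed into $\partial M$.

By the framing and lemma 2.9(1), the points of $\partial M$ with non-trivial stabiliser form a finite union of submanifolds of codimension at least $5$. So we can deform $f$ into the free part of $\partial M$. Since $2j<p-1$, general position in the quotient of the free part makes $f$ an embedding with pairwise disjoint $G$-translates.

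The normal bundle of $f$ in $\partial M$ is stably trivial and has rank $p-1-j>j$, so it is trivial. For a given trivialisation, the obstruction to extending the framing over the corresponding handle lies in $\pi_j(\mathrm O(p))$. The map $\pi_j(\mathrm O(p-1-j))\to\pi_j(\mathrm O(p))$ is surjective, so this obstruction vanishes for a suitable trivialisation. This is the usual argument of framed surgery [KM, §6].

Attach this handle and its translates, and transport the framing by $G$. The $G$-homotopy equivalence with the corresponding subcomplex of $Z$ extends over the new orbit.

*Conclusion.* After finitely many steps we obtain a compact $G$-manifold $D$ which is $G$-homotopy equivalent to $Z$. The action is faithful, since $W$ is. The manifold $D$ is contractible, and its boundary is simply connected because $(D,\partial D)$ is $(p-4)$-connected. By Smale's theorem, a compact contractible smooth manifold of dimension at least $6$ with simply connected boundary is diffeomorphic to the standard disc [Mi, §9]. ∎

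*Proof of theorem 2.4.* Pull back the bundle of proposition 2.8 along a $G$-map $D\to Z$. As $D$ is compact, the pull-back is induced by an equivariant map from $D$ to the projective space of a quaternionic representation of $\widetilde G$ (cf. [Sg, §2]). This map is equivariantly homotopic to a smooth one [Bd, VI.4]. So the pull-back is isomorphic to a smooth equivariant bundle $L$, which is again odd. ∎

### Low dimensions

We do not decide the question for the spheres $S^n$ with $5\le n\le13$. Nor do we know whether the rate of growth in theorem 2.2 is optimal.

## References

[Bd] G. E. Bredon, *Introduction to compact transformation groups*, Academic Press, 1972.

[Br] K. S. Brown, *Cohomology of groups*, Graduate Texts in Math. 87, Springer, 1982.

[CKS] W. Chen, S. Kwasik and R. Schultz, *Finite symmetries of $S^4$*, Forum Math. 28 (2016).

[DH] R. M. Dotzel and G. C. Hamrick, *$p$-group actions on homology spheres*, Invent. Math. 62 (1981).

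[DL] J. Dinkelbach and B. Leeb, *Equivariant Ricci flow with surgery and applications to finite group actions on geometric 3-manifolds*, Geom. Topol. 13 (2009).

[EL] A. L. Edmonds and R. Lee, *Fixed point sets of group actions on Euclidean space*, Topology 14 (1975).

[FH] W. Fulton and J. Harris, *Representation theory*, Graduate Texts in Math. 129, Springer, 1991.

[FR] E. E. Floyd and R. W. Richardson, *An action of a finite group on an $n$-cell without stationary points*, Bull. Amer. Math. Soc. 65 (1959).

[GMZ] A. Guazzi, M. Mecchia and B. Zimmermann, *On finite groups acting on acyclic low-dimensional manifolds*, Fund. Math. 215 (2011).

[Hu] B. Huppert, *Endliche Gruppen I*, Springer, 1967.

[KM] M. Kervaire and J. Milnor, *Groups of homotopy spheres I*, Ann. of Math. 77 (1963).

[Mi] J. Milnor, *Lectures on the h-cobordism theorem*, Princeton University Press, 1965.

[Mu] I. Mundet i Riera, *Finite group actions on homology spheres and manifolds with nonzero Euler characteristic*, J. Topol. 12 (2019).

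[O1] R. Oliver, *Fixed-point sets of group actions on finite acyclic complexes*, Comment. Math. Helv. 50 (1975).

[O2] B. Oliver, *Fixed point sets and tangent bundles of actions on disks and Euclidean spaces*, Topology 35 (1996).

[OS] B. Oliver and Y. Segev, *Fixed point free actions on $\mathbb Z$-acyclic 2-complexes*, Acta Math. 189 (2002).

[Qu] D. Quillen, *The Adams conjecture*, Topology 10 (1971).

[Ra] A. D. Rahm, *Homology and $K$-theory of the Bianchi groups*, C. R. Math. Acad. Sci. Paris 349 (2011).

[SC] I. Sadofschi Costa, *Group actions of $A_5$ on contractible 2-complexes*, preprint, 2020.

[Se] J.-P. Serre, *Linear representations of finite groups*, Graduate Texts in Math. 42, Springer, 1977.

[Sg] G. Segal, *Equivariant $K$-theory*, Publ. Math. IHÉS 34 (1968).

[Sw] R. G. Swan, *Induced representations and projective modules*, Ann. of Math. 71 (1960).

[Zi] B. Zimmermann, *On topological actions of finite, non-standard groups on spheres*, Monatsh. Math. 183 (2017).
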